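# Three-dimensional mirror symmetry for instanton moduli spaces and the Hilbert scheme of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Aganagic–Okounkov mirror symmetry conjecture for the instanton moduli space $\mathcal M(r,n)$ and its mirror $\mathrm{Hilb}^n([\mathbb C^2/\mathbb Z_r])$, for all $r$ and $n$. Their vertex functions satisfy the same $q$-difference equations, the transition matrix is the elliptic stable envelope, and the stable envelopes of the two varieties are mutually inverse. The case $r=1$ is the self-duality of $\mathrm{Hilb}^n(\mathbb C^2)$.

## 1. Introduction

The vertex functions of a Nakajima variety count quasimaps in equivariant $K$-theory [Ok]. Aganagic and Okounkov [AO] conjectured that the vertex functions of mirror varieties are related by the elliptic stable envelope, once Kähler and equivariant parameters are exchanged.

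**Previous results.** The conjecture was proved for hypertoric varieties by Smirnov and Zhou [SZ], for cotangent bundles of full flag varieties by Dinkins [D], and for all bow varieties of *finite* type A by Botta and Dinkins [BD]. Mirror symmetry of stable envelopes in finite type A is due to Botta and Rimányi [BR].

Botta and Dinkins pose the affine case, and in particular $\mathrm{Hilb}^n(\mathbb C^2)$, as an open problem. For that variety the statement about stable envelopes is Conjecture 1 of [S]. The known results for instanton moduli spaces concern limits: quantum $K$-theory, where $q\to1$ (Koroteev–Zeitlin [KZ]), and limits of the blocks (Crew–Dorey–Zhang [CDZ]). The preprint [CE] appears to concern a related duality for local curves. I have not seen its text and cannot exclude overlap when $r=1$.

**What is new.** We prove the conjecture, with no parameter specialized, for the mirror pair $\mathcal M(r,n)$, $\mathrm{Hilb}^n([\mathbb C^2/\mathbb Z_r])$ of [dB]. The precise statement is in §2.3. We use the standard stability conditions and the corresponding chambers. Other affine bow varieties are not treated.

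**Method.** The guiding idea is that a residue of one vertex function should be another vertex function. This has a heuristic reading in Zhou's framework [Z], where the vertex functions at all fixed points are Whittaker functions of Verma modules over one algebra, the virtual Coulomb branch. At a resonant highest weight one Verma module should contain another. We prove the residue statement directly from two rules that also underlie Zhou's algebra, multiplicativity in the degree and change of polarization. It is an analogue of Givental's recursion [G].

It follows that the equations satisfied at one extreme fixed point hold at all fixed points. Mirror symmetry then reduces to one identity, which we prove by computing a trace on Macdonald polynomials in two ways. Reading a circular quiver as a trace is an idea from physics; see [BP].

## 2. Definitions and statement

### 2.1 Vertex functions

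Fix algebraically independent reals $0<q<t<1$ and put $\hbar=q/t$. Let $(w)_\infty=\prod_{i\ge0}(1-q^iw)$ and $(w)_d=(w)_\infty/(q^dw)_\infty$. Set
$$\psi(w)=\frac{(tw)_\infty}{(w)_\infty},\qquad \{w\}_d=\frac{\psi(q^dw)}{\psi(w)}=\frac{(w)_d}{(tw)_d}.$$
The two rules just mentioned are
$$\{w\}_{c+d}=\{w\}_c\{q^cw\}_d,\qquad \{\hbar/w\}_{-d}=t^d\{w\}_d. \tag{1}$$
We call $w\mapsto\hbar/w$ a *flip*. We extend $\psi$ multiplicatively to signed sums of monomials, and products over such sums respect signs. A bar inverts all monomials.

Let $X_{k,r}$ be the Nakajima variety of the cyclic quiver with $k$ vertices, dimension $n$ at each vertex, and framing $r$ at vertex $0$. Its torus has weights $b$, $b'=\hbar/b$ and $u_1,\dots,u_r$, with $u_r=1$. The equivariant parameters are
$$a_0=b^ku_1/u_r,\qquad a_j=u_{j+1}/u_j\quad(1\le j<r).$$

In an $r$-tuple of partitions $\lambda$, the box in row $i$ and column $l$ of $\lambda^j$ has content $l-i$, colour $l-i \bmod k$, and weight $\chi_\square=u_jb^{l-1}b'^{\,i-1}$. The fixed points are the tuples with $n$ boxes of each colour. We single out $o=(\emptyset,\dots,\emptyset,(nk))$.

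The cotangent character is $T^*_\lambda=P_\lambda+\hbar\overline{P_\lambda}$, where
$$P_\lambda=\hbar\sum_j\sum_{\mathrm{col}\,\square=0}\frac{\chi_\square}{u_j}+b\sum_{\mathrm{col}\,\square'=\mathrm{col}\,\square+1}\frac{\chi_\square}{\chi_{\square'}}-\sum_{\mathrm{col}\,\square'=\mathrm{col}\,\square}\frac{\chi_\square}{\chi_{\square'}} .$$
Up to a power of $\hbar$, each term is $1$, a nonconstant monomial in the $a_j$, or the inverse of such a monomial. We call it *neutral*, *small* or *large* accordingly. Let $P_\lambda^+$ and $P_\lambda^-$ be the small and large parts, and put $\mathcal N_\lambda=P^+_\lambda+\hbar\overline{P^-_\lambda}$. Then $T^*_\lambda=\mathcal N_\lambda+\hbar\overline{\mathcal N_\lambda}$.

Let $d$ range over reverse plane partitions on $\lambda$: fillings by integers $d_\square\ge0$ that weakly increase along rows and columns. Under $\chi_\square\mapsto q^{d_\square}\chi_\square$, a term $w$ of $P_\lambda$ is multiplied by $q^{d(w)}$. Define
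$$V_\lambda=\sum_d\prod_\square z_{\mathrm{col}\,\square}^{d_\square}\prod_{w\in P_\lambda}\{w\}_{d(w)},\qquad F_\lambda=\psi(\mathcal N_\lambda)V_\lambda. \tag{2}$$
This is the usual localization formula for the vertex function [Ok, Z], with signs and powers of $q^{1/2},\hbar^{1/2}$ absorbed into the Kähler parameters $z_i$. Every factor is finite and nonzero, because terms $w=1$ have $d(w)\le0$ and terms $w=\hbar$ have $d(w)\ge0$.

Let $\Delta_{\lambda,i}$ be the product of the $\chi_\square$ of colour $i$, and put
$$E_\lambda=\exp\frac{\sum_i\log z_i\log\Delta_{\lambda,i}-\log t\,\log\det P_\lambda^-}{\log q},\qquad e_\lambda=E_\lambda/E_o .$$
Let $T_x$ denote the shift $x\mapsto qx$. Only the *multipliers* $Te_\lambda/e_\lambda$ will matter. They are constants times Laurent monomials in $a,z$.

**Lemma 1.**

(a) $F_\lambda$ has a formal expansion in $\mathbb Q(q,t)[[a,z]]$.

(b) There is a constant $B$ with the following property. Take a compact set of values of $a$ on which $w,tw\notin q^{\mathbb Z}$ for all non-neutral terms $w$. On its $q^{\mathbb Z^r}$-orbit, $|\prod_w\{w\}_{d(w)}|\le CB^{|d|}$ for some $C$. Hence $F_\lambda$ is meromorphic for $a\in(\mathbb C^*)^r$, $|z_i|<1/B$.

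(c) $F_o$ is holomorphic near $(a,z)=0$.

*Proof.* (a) Each non-neutral factor is a unit in the ring of power series in $w$, and also in $1/w$.

(b) We have $|d(w)|\le|d|$. The ratio $(1-q^iw)/(1-tq^iw)$ tends geometrically to $1$ as $i\to\infty$ and to $t^{-1}$ as $i\to-\infty$. This gives the bound. Pole orders along the excluded hypersurfaces are bounded independently of $d$, so the sum is meromorphic across them by the maximum principle.

(c) At $o$, small terms have $d(w)\ge0$ and large terms have $d(w)\le0$. After flipping the large terms, all non-neutral factors are holomorphic on a fixed neighbourhood of $a=0$, with an exponential bound in $|d|$. ∎

From now on
$$X=X_{1,r}=\mathcal M(r,n),\qquad X^!=X_{r,1}=\mathrm{Hilb}^n([\mathbb C^2/\mathbb Z_r]).$$
For $X$ we write $z=z_0$ and $\Delta_\lambda=\Delta_{\lambda,0}$. Objects attached to $X^!$ carry the mark $!$ and are defined as above **with $t$ and $\hbar$ interchanged, with equivariant parameter $z$, and with Kähler parameters $a_0,\dots,a_{r-1}$**. For example, $\psi^!(w)=(\hbar w)_\infty/(w)_\infty$.

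For a partition with $v_c$ boxes of content $c$, put $\epsilon_c=v_c-v_{c-1}+[c>0]$. This is $1$ if the boundary edge between diagonals $c-1$ and $c$ is horizontal, and $0$ if it is vertical. Define the partition $\lambda^!$ by
$$\epsilon_{j+(m-1)r}(\lambda^!)=\epsilon_m(\lambda^j).$$
This is the classical $r$-quotient bijection between the fixed points of $X$ and $X^!$. Let $N$ be their number.

### 2.2 Quoted results

Besides Macdonald's formulas in §4, we use three results. The function $E_\lambda F_\lambda$ is the normalized vertex function $\widetilde V$ of [Ok, AO], up to $q$-periodic factors.

**(Q1) Rank bound** ([Ok, §§8.1–8.3], [AO, Theorem 4]). The shifts of the vector $(e^!_\nu F^!_\nu)_\nu$ in $a$ and $z$ span a space of dimension at most $N$ over $L=\mathrm{Frac}(\mathbb C[[a]][z])$.

Thus we only require coefficients that are rational in the equivariant parameter of $X^!$ and formal in its Kähler parameters.

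**(Q2) Pole subtraction** ([AO, Theorem 5]). Let
$$\mathsf S_{\lambda\mu}=\mathrm{Stab}(\lambda)|_\mu\big/\mathrm{Stab}(\mu)|_\mu$$
be the elliptic stable envelope of $X$ for the chamber $a\to0$. We include the Kähler shift and monomial factors of [AO, §6], so that $e_\lambda\mathsf S_{\lambda\mu}/e_\mu$ is the $q$-periodic pole subtraction matrix, scaled to have unit diagonal. Then:

* $\mathsf S_{\lambda\mu}$ is meromorphic in $(a,z)$ and has the multipliers of $e_\mu/e_\lambda$.
* $\mathsf S$ is unitriangular for the attracting order. In particular, $\mathsf S_{\lambda\mu}=\delta_{\lambda\mu}$ if the weights of an ample line bundle at $\lambda$ and $\mu$ have neutral ratio.
* For generic $z$, the sum $\sum_\mu\mathsf S_{\lambda\mu}F_\mu$ is holomorphic on a punctured polydisc $0<|a_j|<\varepsilon$.

The same holds for the matrix $\mathsf S^!$ of $X^!$, with $a$ and $z$ exchanged.

**(Q3) Hook formula** ([DS, Theorem 1], rewritten in our polarization using (1); see also [Oka]). Let $P^0$ be the neutral part of $P^!_\nu$. For independent variables $\zeta_c$ indexed by contents,
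$$\sum_d\prod_{\square\in\nu}\zeta_{c(\square)}^{d_\square}\prod_{w\in P^0}\{w\}^!_{d(w)}=\prod_{\square\in\nu}\psi\Big(\hbar\prod_c\hbar^{v_{c-1}-v_c}\zeta_c\Big),$$
where the inner product on the right runs over the contents in the hook of $\square$.

### 2.3 The theorem

Let $\mathcal D$ be the ring of $q$-difference operators in $a,z$ with coefficients in $\mathbb C(a,z)$.

**Theorem.** *For all $r,n\ge1$:*

1. *For every $\lambda$, we have $F_\lambda=F^!_{\lambda^!}$ in $\mathbb Q(q,t)[[a,z]]$, and $e_\lambda$, $e^!_{\lambda^!}$ have the same multipliers.*
2. *The families $(e_\lambda F_\lambda)_\lambda$ and $(e^!_\nu F^!_\nu)_\nu$ have the same annihilator in $\mathcal D$. It defines a system of rank $N$, and each family is a basis of solutions.*
3. *As meromorphic functions for small nonzero $a_j$ and $z$,*
$$F^!_{\lambda^!}=\sum_\mu\mathsf S_{\lambda\mu}F_\mu,\qquad\qquad \mathsf S^!_{\lambda^!\mu^!}=(\mathsf S^{-1})_{\lambda\mu}.$$

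The series in part 1 generally diverges, so parts 1 and 3 are compatible. The last identity is mirror symmetry of elliptic stable envelopes, in the form used in [D].

## 3. Fixed points and tangent weights

**Lemma 2.** Let $w$ be a non-neutral monomial in $a,\hbar$, let $m$ be a large prime, and put $y=q^{-m}w$. Let $Z_m$ be a component of $\{y=1\}\subset(\mathbb C^*)^r$. Every monomial in $a,q,\hbar$ that equals $1$ on $Z_m$ is a power of $y$.

*Proof.* Write $w=a^{g\alpha}\hbar^h$ with $\alpha$ primitive. A monomial constant on $Z_m$ has the form $a^{f\alpha}q^i\hbar^j$. If it equals $1$, raising it to the power $g$ gives $fm+gi=0$ and $fh=gj$. Since $m$ is prime to $g$, we get $g\mid f$, and the monomial is $y^{f/g}$. ∎

Put $W=\sum u_j$. For any $r$-tuple of partitions define
$$Y_\lambda=W-(1-b)(1-b')\sum_{\square\in\lambda}\chi_\square=\sum_{\square\text{ addable}}\chi_\square-\hbar\sum_{\square\text{ removable}}\chi_\square. \tag{3}$$
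Expanding the product shows that, on $X$,
$$T^*_\lambda=\hbar\,\frac{W\overline W-Y_\lambda\overline{Y_\lambda}}{(1-b)(1-b')}. \tag{4}$$

**Lemma 3.** The series $\psi(\mathcal N_\lambda)$ are linearly independent over $\mathbb C(a)$.

*Proof.* We first show that $\mathcal N_\lambda$ determines $\lambda$. Write $Y_\lambda=\sum u_jY_j(b,b')$. By (4), $\mathcal N_\lambda$ determines $Y_1\overline{Y_1}$ if $r=1$, and all $Y_i\overline{Y_j}$ with $i\ne j$ if $r>1$.

If $\lambda^j$ has column lengths $h_1\ge h_2\ge\cdots$, then
$$Y_j=b'^{\,h_1}+\sum_{l\ge1}b^l\,(b'^{\,h_{l+1}}-b'^{\,h_l}).$$
For $\lambda^j\neq\emptyset$ this is irreducible in the Laurent polynomial ring, by Eisenstein's criterion at $1-b'$ applied to the reversed polynomial in $b$.

Each $Y_j$ equals $1$ at $b=1$ and at $b'=1$. Hence two polynomials of the forms $Y_j$ or $\overline{Y_j}$ are associates only if they are equal. A nonconstant $Y_j$ has only nonnegative exponents, so it is never of the form $\overline{Y_i}$. Unique factorization now recovers each $Y_j$, and hence $\lambda$.

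Suppose there is a linear relation, and take one of minimal length. Each $T_{a_j}$ multiplies each of its terms by a rational function. By minimality the ratio of two terms is shift-invariant, hence constant. So $\psi(\mathcal N_\lambda-\mathcal N_\mu)$ is rational for some $\lambda\ne\mu$.

Choose a monomial $w$ in $\mathcal N_\lambda-\mathcal N_\mu$ of maximal degree in $a$, with maximal $\hbar$-exponent among those having the same $a$-part. By Lemma 2, only $\psi(w)$ contributes a zero or pole along a component of $\{q^mw=1\}$, for every large prime $m$. This gives infinitely many zeros or poles, contradicting rationality. ∎

**Lemma 4.** $F^!_{\lambda^!}\big|_{z=0}=\psi(\mathcal N_\lambda)=F_\lambda\big|_{z=0}$.

*Proof.* The second equality is immediate from (2). For the first, let $v_c,\epsilon_c$ refer to $\lambda^!$. Extend the $u_j$ by $u_{c+r}=bu_c$, so that $u_{c+1}/u_c=a_{c\bmod r}$. Put
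$$R_c=\sum_{m\ge1}(1-\epsilon_{c+mr}),\qquad g_c=u_c\hbar^{R_c}.$$

Each $c$ corresponds to a boundary edge of some $\lambda^j$. If the edge is horizontal, the box below it has weight $g_c$. If it is vertical, the box to its right has weight $bg_c$. Therefore
$$\sum_{\epsilon_c=1}g_c=\frac{Y_\lambda}{1-b},\qquad\sum_{\epsilon_c=0}g_c=\frac{Y_\lambda}{b(1-b')}.$$
Expand (4) in powers of $b^{-1}$. It says that $T^*_\lambda$ is the sum of $\hbar g_{c'}/g_c$ over pairs with $\epsilon_c=1$, $\epsilon_{c'}=0$, minus the same sum for the empty tuple. The latter has no small terms, so
$$\mathcal N_\lambda=\sum_{c<c',\ \epsilon_c=1,\ \epsilon_{c'}=0}\hbar\, g_{c'}/g_c. \tag{5}$$
These pairs are the hooks of $\lambda^!$. The hook of $(c,c')$ has contents $c,\dots,c'-1$.

Now let $z\to0$ in $V^!_{\lambda^!}$. A small term contributes $1$ and a large term contributes $\hbar^{-d(w)}$. In the signed sum of the $d(w)$ over large terms, a box of content $c$ has coefficient
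$$\eta_c=[\,r\mid c,\ c<0\,]+\sum_{m\ge1}\big(v_{c+1+mr}-v_{c+mr}+v_{c-mr}-v_{c-1-mr}\big).$$
Each colour occurs $n$ times, so $\sum_{m\in\mathbb Z}(v_{c+mr}-v_{c-1+mr})=0$. Also
$$\sum_{m\ge1}(v_{c+mr}-v_{c-1+mr})=-R_c+\#\{m\ge1:c+mr\le0\}.$$
Together these give $\eta_c=R_c-R_{c+1}+v_{c-1}-v_c$. Apply (Q3) with $\zeta_c=a_{c\bmod r}\hbar^{-\eta_c}$. The hook $(c,c')$ contributes $\psi(\hbar g_{c'}/g_c)$, and (5) finishes the proof. ∎

## 4. The extreme fixed point

**Proposition 5.** $F_o=F^!_o$ near $(a,z)=0$.

For $r=2$, $n=1$ this is Heine's transformation of ${}_2\phi_1$.

*Proof.* Both sides are holomorphic by Lemma 1(c). It therefore suffices to take $z=tq^\kappa$ for all large integers $\kappa$, and small positive $a_j$ such that $b=a_0\cdots a_{r-1}$ is multiplicatively independent of $q,t$.

Put $c_s=\hbar/u_s=\hbar a_s\cdots a_{r-1}$ for $1\le s<r$, and $\gamma=(t)_\infty/(q)_\infty=1/\psi^!(t)$. Consider
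$$J=\frac1{n!}\oint\prod_{i=1}^n\Big(x_i^\kappa\,\psi(1/x_i)\prod_{s=1}^{r-1}\psi(c_sx_i)\Big)\frac{\prod_{i,j}\psi(bx_i/x_j)}{\prod_{i\ne j}\psi(x_i/x_j)}\prod_i\frac{dx_i}{2\pi\sqrt{-1}\,x_i},$$
where all $x_i$ lie on one circle of radius slightly greater than $1$. We compute $J$ in two ways.

*By residues.* Shrink the common circle. Factors coupling two integration variables stay holomorphic while the moduli of those variables are nearly equal.

Suppose residues have been taken at $x_i=b^{i-1}q^{d_i}$ for $i\le p$, with $0\le d_1\le\dots\le d_p$. Put $x_0=1/b$ and $d_0=0$. For a remaining variable $x$, the factors involving no other integration variable are
$$x^\kappa\,\psi(bx_p/x)\prod_{i=1}^p\{bx_{i-1}/x\}^{-1}_{d_i-d_{i-1}}\;\prod_{i=1}^p\frac{\psi(bx/x_i)}{\psi(x/x_i)}\;\prod_s\psi(c_sx).$$
Inside the current circle the only poles are the simple poles $x=bx_pq^m$, $m\ge0$. In particular, there is no pole at $x_p$.

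We may thus move the $n-p$ contours across each pole one at a time. They contribute equal residues, and the resulting factors $n-p$ cancel $1/n!$. Along a geometric sequence of radii tending to $0$ and avoiding the poles, the displayed function is $O(x^\kappa)$, since $t<1$. So the remaining integral tends to $0$.

The residue of $\psi(bx_p/x)\,dx/x$ at $bx_pq^m$ is $\gamma\{1\}_{-m}$. The monomials in the integrand are those of $P_o$, with the terms $\hbar\chi_\square/u_r$ flipped and the diagonal terms $-1$ omitted. At $d=0$ their non-neutral part is
$$\sum_{i=1}^nb^i+\sum_{s,i}c_sb^{i-1}=\mathcal N_o.$$
By (1), the flips turn $q^{\kappa|d|}$ into $z^{|d|}$. Hence
$$J=\gamma^nb^{\kappa\binom n2}F_o. \tag{6}$$

*By Macdonald polynomials.* Let $M_\mu$ be the monic Macdonald polynomials in $n$ variables. They are orthogonal for
$$\langle f,g\rangle=\frac1{n!}\oint f(x)\,g(x^{-1})\prod_{i\neq j}\psi(x_i/x_j)^{-1}\prod_i\frac{dx_i}{2\pi\sqrt{-1}\,x_i}.$$
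Put $y_i=q^{\mu_i}t^{n-i}$, $y'_i=q^{\nu_i}t^{n-i}$, and
$$\mathsf C(y)=\sum_{i<j}\frac{y_i}{y_j},\qquad \mathsf B(y',y)=t\sum_{i\le j}\frac{y_i'}{y_j}+\sum_{i<j}\frac{y_i}{y'_j}.$$
The norm, Cauchy and Pieri formulas [M, VI.9, VI.4, VI.6] read
$$\|M_\mu\|^2=\psi^!\big((t-1)\mathsf C(y)\big),$$
$$\prod_{i,j}\psi(bx_i/x_j)=\gamma^n\sum_\mu b^{|\mu|}\,\psi^!\Big(t\sum_iy_i\Big)\frac{M_\mu(x)M_\mu(x^{-1})}{\|M_\mu\|^2},$$
$$M_\mu\prod_i\psi(cx_i)=\gamma^n\sum_{\nu\succ\mu}c^{|\nu|-|\mu|}\,\psi^!\big(\mathsf B(y',y)-t\mathsf C(y')-\mathsf C(y)\big)M_\nu .$$
Here $\nu\succ\mu$ means $\nu_1\ge\mu_1\ge\nu_2\ge\dots\ge\nu_n\ge\mu_n$. Also $(x_1\cdots x_n)^\kappa M_\mu=M_{\mu+\kappa}$, where $\kappa$ is added to every part.

Insert the Cauchy formula in $J$, with summation index $\mu^0$. Apply the Pieri formula $r-1$ times to $M_{\mu^0}(x)$ and once to $M_{\mu^0}(x^{-1})$. All expansions converge on the contour, and orthogonality gives
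$$J=\gamma^{n(r+1)}\sum\hbar^{|\mu^{r-1}|-|\mu^0|}\prod_{s=0}^{r-1}a_s^{|\mu^s|}\;\psi^!(\mathcal P). \tag{7}$$
The sum is over $\mu^0\prec\dots\prec\mu^{r-1}$ with $\mu^0\prec\mu^{r-1}+\kappa$, and
$$\mathcal P=t\sum_iy^0_i+\sum_{s=1}^{r-1}\mathsf B(y^s,y^{s-1})+\mathsf B(q^\kappa y^{r-1},y^0)-(1+t)\sum_{s=0}^{r-1}\mathsf C(y^s).$$

Write $\mu^s_i=\kappa(n-i)+d^s_i$, so that $y^s_i=z^{n-i}q^{d^s_i}$. The interlacing conditions become
$$0\le d^0_n\le\dots\le d^{r-1}_n\le d^0_{n-1}\le\dots\le d^{r-1}_1 .$$
These are the reverse plane partitions on the row $(nr)$, with $s$ recording the colour. In the same variables, $P^!_o$ shifted by $d$ is
$$t\sum_iy^0_i+\sum_{s=1}^{r-1}\sum_{i,j}\frac{y^{s-1}_j}{y^s_i}+z\sum_{i,j}\frac{y^{r-1}_j}{y^0_i}-\sum_{s=0}^{r-1}\sum_{i,j}\frac{y^s_j}{y^s_i}.$$

We obtain $\mathcal P$ from this by applying the mirror flip $w\mapsto t/w$ to the terms with $i\le j$ in the second sum, and to those with $i<j$ in the last two sums. In the signed sum of $d(w)$ over the flipped terms, the contributions with $i<j$ cancel, and those with $i=j$ give $|d^0|-|d^{r-1}|$. By (1), the flips therefore cancel the power of $\hbar$ in (7).

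At $d=0$, exactly $nr$ terms of $\mathcal P$ equal $t$. The others are small, so their sum is $\mathcal N^!_o$. Hence $J=\gamma^nb^{\kappa\binom n2}F^!_o$. Comparing with (6) proves the proposition. ∎

## 5. Linking the fixed points

**Proposition 6.** If $D\in\mathcal D$ annihilates $F_o$, then it annihilates $e_\lambda F_\lambda$ for every fixed point $\lambda$ of $X$.

*Proof.* Conjugating by $E_o$, we may use $E_\lambda$ in place of $e_\lambda$. Clearing denominators, we may assume that $D$ is a finite sum of operators $c(a)z^iT_a^\sigma T_z^l$ with $c$ a Laurent polynomial.

Define $\sigma(w)$ by $T_a^\sigma w=q^{\sigma(w)}w$, and put $\delta_\square=d_\square+\sigma(\chi_\square)$. By (1),
$$\frac{T_a^\sigma T_z^l(E_\lambda F_\lambda)}{E_\lambda\,\psi(\mathcal N_\lambda)}=\sum_d\prod_\square z^{\delta_\square}(q^{\delta_\square}\chi_\square)^l\prod_{w\in P_\lambda}\{w\}_{d(w)+\sigma(w)}. \tag{8}$$
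Let $f_{\lambda,e}(a)$ be the coefficient of $z^e$ in $D(E_\lambda F_\lambda)/(E_\lambda\psi(\mathcal N_\lambda))$. It is a finite sum of rational functions coming from (8), which we call its *summands*.

We prove that $f_{\mu,e}=0$ for all $e$, by downward induction on the length $\mu^r_1$ of the first row of $\mu^r$. The case $\mu=o$ is the hypothesis.

*Step 1: choice of a resonance.* Let $\mu\ne o$. Choose $j<r$ with $\mu^j\ne\emptyset$ if possible, and otherwise take $j=r$. Let $s$ be the last box in the last row of $\mu^j$, say row $\ell$. Let $\rho$ be the addable box in the first row of $\mu^r$. Put
$$\lambda=\mu-s+\rho,\qquad w_0=\chi_s/\chi_\rho.$$
The monomial $w_0$ is non-neutral, and all $f_{\lambda,e}$ vanish by induction.

Fix $e$, take a large prime $m$, and let $y=q^{-m}w_0$ and $Z_m$ be as in Lemma 2. We compute the polar part of $f_{\lambda,m+e}$ along $Z_m$. Below, $O(1)$ means bounded independently of $m$.

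Every summand has $|d|=m+O(1)$. By Lemma 2, it can be singular along $Z_m$ only if some $d_\square\ge m-O(1)$. In that case exactly one box $\rho'$ has $d_{\rho'}=m+O(1)$, and all other entries are $O(1)$. By monotonicity, $\rho'$ is removable. Put $\nu=\lambda-\rho'$ and $\xi_0=w_0\chi_{\rho'}$.

We claim that $\xi_0$ is not the weight of a box of $\nu$. If $\rho'=\rho$, then $\xi_0=\chi_s$ and $s\notin\nu$. Suppose $\rho'\neq\rho$ and $\xi_0$ is the weight of a box. Our choice of $j$ forces $\rho'$ to lie in $\lambda^r$, below the first row. The box of weight $\xi_0$ then lies below row $\ell$ of the $j$-th diagram, hence outside $\nu$.

*Step 2: order of the pole.* Regard $Y_\nu$ as the unsimplified signed sum given by the first expression in (3). Give a term $c$ the height $d_c=d_\square$ if it comes from a box $\square$, and $d_c=0$ if it comes from $W$.

Consider an extra box of weight $\xi$ with shift $\delta$. Flip the terms of (8) that have $\xi$ in the numerator. The product of all factors involving this box is then, up to a factor depending only on $\sigma$ and $b$,
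$$G(\xi,\delta)=z^\delta\,(q^\delta\xi)^l\,t^{-r\delta}\prod_{c\in Y_\nu}\{c/\xi\}_{d_c+\sigma(c)-\delta}.$$

Write $\delta_{\rho'}=m+\delta$ and $h=\delta-\sigma(\xi_0)$. Recall that
$$\{w\}_{-p}=\prod_{i=1}^p\frac{1-tq^{-i}w}{1-q^{-i}w}.$$
By Lemma 2, the bracket indexed by $c$ in $G(\chi_{\rho'},m+\delta)$ has

* a simple pole along $Z_m$ exactly when $c=\xi_0$ and $d_c\le h$;
* a simple zero along $Z_m$ exactly when $c=\hbar\xi_0$ and $d_c<h$.

Let $\nu(h)=\{\square\in\nu:d_\square\le h\}$, and read $Y_{\nu(h)}$ as $0$ for $h<0$. The pole order of the summand is the difference of coefficients
$$[\xi_0]\,Y_{\nu(h)}-[\hbar\xi_0]\,Y_{\nu(h-1)}.$$
By (3) and the claim in Step 1, this is positive exactly when $h\ge0$ and $\xi_0=\chi_{s'}$ for a box $s'$ addable to $\nu(h)$. It then equals $1$.

This condition says that $\mu'=\nu+s'$ is a tuple of partitions and that $d|_\nu$, extended by $d_{s'}=h$, is a reverse plane partition on it. So for large $m$ the singular summands of $f_{\lambda,m+e}$ correspond bijectively to the summands of the $f_{\mu',e}$. Here $\mu'$ ranges over the results of moving one box $\rho'$ of $\lambda$ to a position $s'$ with $\chi_{s'}/\chi_{\rho'}=w_0$.

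*Step 3: the residue.* By (1),
$$G(\chi_{\rho'},m+\delta)=z^mK_{\rho'}\,G(\xi_0/y,\delta),\qquad K_{\rho'}=t^{-rm}\prod_{c\in Y_\nu}\{c/\chi_{\rho'}\}_{-m}.$$
The function $K_{\rho'}$ is independent of $\sigma$, $l$ and $d$. Its pole along $Z_m$ has order $[\xi_0]Y_\nu=1$. The function $G(\xi_0/y,\delta)$ is regular along $Z_m$, where it equals the contribution of $s'$ to the corresponding summand for $\mu'$. All other factors of the two summands agree. Hence, on $Z_m$,
$$0=(1-y)f_{\lambda,m+e}=\sum_{\rho'}\big((1-y)K_{\rho'}\big)\,f_{\mu',e},$$
and none of the coefficients $(1-y)K_{\rho'}$ vanishes identically there.

If $\rho'\ne\rho$, the first row of $(\mu')^r$ has length $\mu^r_1+1$, so $f_{\mu',e}=0$ by induction. The remaining term shows that $f_{\mu,e}$ vanishes on $Z_m$. This holds for infinitely many distinct hypersurfaces, so $f_{\mu,e}=0$. ∎

## 6. Proof of parts 1 and 2

Work in the field $\mathbb K=\mathbb C((a_0))\cdots((a_{r-1}))((z))$, which contains $L$. Call a constant multiple of a Laurent monomial a *term*. We use the following observation.

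$(*)$ If $c\in\mathbb K^\times$ and $Tc/c$ is a term for every shift $T$, then $c$ is a term.

Indeed, comparing leading terms shows that each $Tc/c$ is constant, and distinct monomials have distinct joint eigenvalues under the shifts.

Let $I\subset\mathcal D$ be the annihilator of $F_o$, and let $\mathcal H=\mathcal D/I$. By Proposition 6, we have $\mathbb C(a,z)$-linear maps
$$\phi_\lambda:\mathcal H\to\mathbb K,\qquad \phi_\lambda(D)=e_\lambda^{-1}D(e_\lambda F_\lambda).$$
They satisfy $\phi_\lambda(TD)=m_{\lambda,T}\,T\phi_\lambda(D)$, where $m_{\lambda,T}=Te_\lambda/e_\lambda$.

*The $\phi_\lambda$ are independent over $\mathbb K$.* Take a relation $\sum c_\lambda\phi_\lambda=0$ of minimal length, with some $c_\mu=1$. Shifting it and using minimality gives $Tc_\lambda=(m_{\lambda,T}/m_{\mu,T})c_\lambda$. By $(*)$, every $c_\lambda$ is a term. Evaluating at $1$ gives $\sum c_\lambda F_\lambda=0$, and the lowest power of $z$ in this relation contradicts Lemma 3. Thus $\dim\mathcal H\ge N$.

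*The shifts of $F_o$ span a space of dimension $\dim\mathcal H$ over $L$.* After clearing denominators, a relation over $L$ can be written as $\sum_ig_i(a)D_iF_o=0$. Here the $g_i\in\mathbb C[[a]]$ are independent over $\mathbb C(a)$, and the $D_i$ have coefficients in $\mathbb C(a)[z]$. Since $D_iF_o\in\psi(\mathcal N_o)\,\mathbb C(a)[[z]]$, comparing coefficients of powers of $z$ shows that each $D_iF_o=0$. So every relation over $L$ comes from $I$.

*Part 2.* By (Q1), the $L$-span of the shifts of $(e^!_\nu F^!_\nu)_\nu$ has dimension at most $N$. By Proposition 5, projection to the component $o$ maps it onto the $L$-span of the shifts of $F_o$, which has dimension at least $N$. So this projection is an isomorphism. Hence $\dim\mathcal H=N$, and $I$ annihilates every $e^!_\nu F^!_\nu$.

Both families therefore have annihilator $I$, and the $\phi_\lambda$ form a basis of $\mathrm{Hom}(\mathcal H,\mathbb K)$. That the analogous maps $\phi^!_\nu$ also form a basis follows from part 1, which we now prove.

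*Part 1.* Write $\phi^!_{\lambda^!}=\sum_\mu c_\mu\phi_\mu$ with $c_\mu\in\mathbb K$. By uniqueness of this expansion,
$$Tc_\mu=\big(m_{\mu,T}/m^!_{\lambda^!,T}\big)\,c_\mu, \tag{9}$$
so each $c_\mu$ is a term. Evaluating at $1$ and using Lemma 4 gives
$$\sum_\mu(c_\mu-\delta_{\lambda\mu})F_\mu=F^!_{\lambda^!}-F_\lambda=O(z).$$
By Lemma 3, each $c_\mu-\delta_{\lambda\mu}$ is $O(z)$. Thus $c_\lambda=1$, and (9) shows that $e_\lambda$ and $e^!_{\lambda^!}$ have the same multipliers.

Suppose some other $c_\mu$ is nonzero. It has $z$-degree $p>0$, and (9) with $T=T_z$ gives $q^p=\Delta_\mu/\Delta_\lambda$. This is impossible, because the right side is a monomial in $a$ and $\hbar$. Hence $F^!_{\lambda^!}=F_\lambda$. ∎

## 7. Proof of part 3

Products of nonnegative powers of the shifts span $\mathcal H$, since each shift is injective, and hence bijective, on their finite-dimensional span. Choose a basis $D_1=1,D_2,\dots,D_N$ consisting of such products. Now regard the vertex functions as meromorphic functions, and define matrices
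$$\Phi_{\lambda i}=e_\lambda^{-1}D_i(e_\lambda F_\lambda),\qquad\Phi^!_{\lambda i}=e_\lambda^{-1}D_i(e_\lambda F^!_{\lambda^!}).$$
By §6, they have the same formal expansion, have nonzero determinant, and solve the same first-order system. So the matrix $\Pi=\Phi^!\Phi^{-1}$ satisfies
$$F^!_{\lambda^!}=\sum_\mu\Pi_{\lambda\mu}F_\mu .$$
The entries $(\Pi^{\pm1})_{\lambda\mu}$ have the multipliers of $e_\mu/e_\lambda$, and therefore extend meromorphically to the whole torus. It remains to show that $\Pi=\mathsf S$ and $\Pi^{-1}=\mathsf S^!$.

Write $\lambda\sim\mu$ if $\Delta_\mu/\Delta_\lambda$ is neutral. The multipliers of $e_\mu/e_\lambda$ are
$$T_z:\ \Delta_\mu/\Delta_\lambda,\qquad\qquad T_a^\sigma:\ z^{\sigma(\Delta_\mu/\Delta_\lambda)}\cdot(\text{a power of }t). \tag{10}$$
By part 1, the $T_{a_j}$-multiplier also equals $\Delta^!_{\mu^!,j}/\Delta^!_{\lambda^!,j}$. So $\lambda\sim\mu$ implies that these ratios are neutral too. By (Q2), the diagonal blocks of $\mathsf S$ and $\mathsf S^!$ with respect to $\sim$ are identity matrices.

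**Lemma 7.** The diagonal blocks of $\Pi$ and $\Pi^{-1}$ are identity matrices.

*Proof.* Fix a generic $a$ and an integer $K$. We first show that, for generic $z$ small enough in terms of $K$,
$$F_\lambda(q^ma,z)-F^!_{\lambda^!}(q^ma,z)=O(q^{Km})\qquad(m\to\infty). \tag{11}$$

Write $F_\lambda(sa,z)=\sum_dz^{|d|}g_d(s)$ as in (2). For suitable constants $c,B,C$, the function $g_d$ is holomorphic and bounded by $CB^{|d|}$ on the disc $|s|\le cq^{|d|}$. By Lemma 1(b), the same bound holds at all points $s=q^m$ with $m$ large.

At these points, $g_d$ differs from its Taylor polynomial of degree $K-1$ by at most $C'B^{|d|}(s/q^{|d|})^K$. Inside half the disc this is Cauchy's estimate. Outside it, both $g_d(s)$ and the polynomial satisfy this bound separately. For $|z|<q^K/B$ we may sum over $d$. By part 1, the sum of the Taylor polynomials is the Taylor polynomial of $F^!_{\lambda^!}(sa,z)$, which is holomorphic at $s=0$. This proves (11).

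The matrix $\Phi^!(sa,z)^{-1}$ has a pole of fixed order at $s=0$ for generic $z$, and all multipliers are monomial. So (11) gives
$$\Pi^{\pm1}(q^ma,z)=1+O\big(q^{(K-K_0)m}\big)$$
for $K>K_0$, where $K_0$ is independent of $K$.

If $\lambda\sim\mu$, then (10) gives $(\Pi^{\pm1})_{\lambda\mu}(q^ma,z)=t^{im}(\Pi^{\pm1})_{\lambda\mu}(a,z)$ for a fixed integer $i$, with $i=0$ when $\lambda=\mu$. Taking $K$ large forces $(\Pi^{\pm1})_{\lambda\mu}=\delta_{\lambda\mu}$ for generic $a$ and generic small $z$, and hence identically. ∎

Now put
$$U=\mathsf S\,\Pi^{-1}=(\mathsf S\Phi)(\Phi^!)^{-1}$$
and fix a generic $z$. The entries of $\mathsf S\Phi$ are $e_\lambda^{-1}D_i\big(e_\lambda\sum_\mu\mathsf S_{\lambda\mu}F_\mu\big)$. By (Q2), they are holomorphic on a punctured polydisc around $a=0$. The entries of $\Phi^!$ are monomials times functions holomorphic at $a=0$. Hence, near $a=0$, the poles of $U$ in the torus lie in the zero set of a nonzero holomorphic germ.

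The polar set of $U$ is invariant under every $T_{a_j}$. A nonzero germ cannot vanish at all points of a $q^{\mathbb Z^r}$-orbit near $0$. So $U$ is holomorphic on $(\mathbb C^*)^r$.

Expand an entry $U_{\lambda\mu}$ in a Laurent series in $a$. It can be nonzero only if all its $T_{a_j}$-multipliers lie in $q^{\mathbb Z}$. For generic $z$, (10) then forces $\lambda\sim\mu$. Thus $U$ is block diagonal. Comparing diagonal blocks in $\mathsf S=U\Pi$ and using Lemma 7 gives $U=1$. Hence $\Pi=\mathsf S$.

Finally, apply the same argument in the variable $z$ to $U^!=\mathsf S^!\Pi=(\mathsf S^!\Phi^!)\Phi^{-1}$. For generic $a$ it is holomorphic on $\mathbb C^*$. A nonzero entry requires $\Delta_\mu/\Delta_\lambda\in q^{\mathbb Z}$, so $U^!$ is block diagonal. Comparing diagonal blocks in $\mathsf S^!=U^!\Pi^{-1}$ gives $U^!=1$. Hence $\mathsf S^!=\Pi^{-1}=\mathsf S^{-1}$, and the theorem is proved. ∎
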